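\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,amsthm,dsfont}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\spr}{\mathbf{spr}}
\newcommand{\dev}{\mathbf{dev}}
\newcommand{\1}{\mathds 1}
\renewcommand{\P}{\mathbb P}
\numberwithin{equation}{section}

\begin{document}
\title{The Radial Spanning Tree: sharp straightness and\\ the number of infinite branches per direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

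\begin{abstract}
The \emph{Radial Spanning Tree} (RST) joins each point of a homogeneous Poisson process in $\R^d$ to its nearest neighbor among the points of smaller norm, the origin included. Garcia-Sanchez proved in 2026 that it is \emph{straight} in every dimension: sub-trees rooted at distance $t$ lie in cones of aperture $t^{-1/2+\varepsilon}$. Consequently, every direction is reached by an infinite branch, and a dense set of directions by several. We show that the optimal aperture is of order $\sqrt{\log t/t}$, and that the number of branches per direction changes with the dimension. For $d=2$, no direction has three branches. For $d=3$, a fixed direction has almost surely exactly one. For $d\geq4$, almost surely \emph{every} direction has continuum many. We also find the growth exponent of the number of infinite branches crossing a large sphere when $d\leq3$. The proofs rest on an exact representation of the direction of an RST path as an isotropic random walk on the sphere.
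\end{abstract}

\section{Introduction}

Fix $d\geq2$ and let $\N$ be a Poisson point process of unit intensity in $\R^d$. For $x\neq0$, let $\Psi(x)$ be the point closest to $x$ among those of $\N\cup\{0\}$ whose Euclidean norm is less than $\|x\|$, and put $\Psi(0)\coloneqq0$. The edges $(x,\Psi(x))$, $x\in\N$, form a tree rooted at $0$, the \emph{Radial Spanning Tree} (RST).

Write $\hat x\coloneqq x/\|x\|$. An \emph{infinite branch} is a sequence of distinct vertices with $u_0=0$ and $\Psi(u_{n+1})=u_n$. It has \emph{direction} $\xi\in\Sp$ if $\hat u_n\to\xi$. Our main question is: \emph{how many infinite branches have a given direction?} Let $V_u$ be the vertex set of the sub-tree rooted at $u\neq0$, and define its \emph{spread} by
\[\spr(u)\coloneqq\sup_{v\in V_u}\|\hat v-\hat u\|.\]
Following Howard and Newman, a tree is \emph{straight} if $\spr(u)\to0$ as $\|u\|\to\infty$.

\begin{Proposition}[Proposition 2.8 in \cite{HN}]\label{prop_HN}
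Consider a straight tree in $\R^d$ with a locally finite vertex set and finite degrees. Assume that the directions of the vertices outside any ball are dense in $\Sp$. Then every infinite branch has a direction, every $\xi\in\Sp$ is the direction of some branch, and the directions shared by several branches are dense.
\end{Proposition}

The main theorem of Garcia-Sanchez \cite{GS26} states that this proposition applies almost surely to the RST for all $d\geq2$. Its proof gives $\spr(u)\leq\|u\|^{-1/2+\varepsilon}$ for all but finitely many $u$. We first identify the exact order.

\begin{Theorem}\label{thm_straight}
For every $d\geq2$ there are $c,C\in(0,\infty)$ such that, almost surely,
\[c\leq\limsup_{u\in\N,\ \|u\|\to\infty}\sqrt{\frac{\|u\|}{\log\|u\|}}\ \spr(u)\leq C.\]
\end{Theorem}

Our main result sharpens the conclusions of Proposition~\ref{prop_HN} in each dimension.

\begin{Theorem}\label{thm_main}
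The following holds for the RST.
\begin{itemize}
\item[\textnormal{(i)}] If $d=2$, then almost surely no three infinite branches have the same direction.
\item[\textnormal{(ii)}] If $d=3$ and $\xi\in\mathbb S^2$ is fixed, then almost surely exactly one infinite branch has direction $\xi$.
\item[\textnormal{(iii)}] If $d\geq4$, then almost surely, for all $\xi\in\Sp$ simultaneously, the set of infinite branches with direction $\xi$ has the cardinality of the continuum.
\end{itemize}
\end{Theorem}

The proofs are quantitative. Let $\chi_r$ count the edges $(x,\Psi(x))$ with $\|\Psi(x)\|<r\leq\|x\|$ that lie on an infinite branch, and let $\chi_r(\xi)$ count those that lie on a branch with direction $\xi$.

\begin{Theorem}\label{thm_count}
Almost surely, as $r\to\infty$, one has $\chi_r=r^{(d-1)/2+o(1)}$ if $d\in\{2,3\}$, whereas if $d\geq4$,
\[\inf_{\xi\in\Sp}\chi_r(\xi)\geq r^{(d-3)/2-o(1)}\quad\text{and}\quad\chi_r\geq r^{d-2-o(1)}.\]
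\end{Theorem}

We do not prove matching upper bounds for $d\geq4$, nor do we determine the largest number of branches sharing a direction when $d=3$.

Let us compare these statements with earlier work. Baccelli and Bordenave \cite{BB} defined the RST and proved straightness in the plane. Still for $d=2$, Baccelli, Coupier and Tran \cite{BCT} deduced uniqueness in a fixed direction from the fact that paths do not cross, and proved $\E\chi_r=o(r)$. Coupier, Saha, Sarkar and Tran \cite{CSST} improved the latter to $\chi_r=o(r^{3/4+\varepsilon})$, almost surely and in mean. Theorem~\ref{thm_count} shows that the almost sure exponent is $1/2$.

Property (i) is known as N3G. It was proved for exponential last passage percolation by Coupier \cite{Cou}, and for the planar \emph{hyperbolic} RST by Coupier, Flammant and Tran \cite{CFT2}. To our knowledge it was open for the Euclidean RST, as was uniqueness in a fixed direction for $d\geq3$. In hyperbolic space, such uniqueness holds in every dimension \cite{CFT1}, and (iii) shows that the Euclidean analogue is false. The threshold between $d=3$ and $d=4$ is the one found by Garcia-Sanchez \cite{GS25} for the connectedness of the Directed Spanning Forest, the local limit of the RST.

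We use the exploration process and history sets of \cite{CSST,GS25,GS26}. The idea of transforming the configuration inside a ball at well-chosen steps is also taken from \cite{GS26}, where it yields symmetric increments. We choose these steps differently and use all orthogonal maps fixing the current vertex. Conditionally on the shapes of the pieces between the steps, the direction of the path is then exactly an isotropic random walk. For $d\geq4$, we deduce that the law of a path coming from far away stays spread out as the Poisson process is revealed, which produces an atomless measure on the branches of each direction. For $d\leq3$, we deduce coalescence estimates. All the estimates on the RST that we need are proved below, and other borrowed ideas are credited where they appear.

\subsection*{Structure of the paper}

Section~\ref{sec_expl} sets the notation. Section~\ref{sec_good} cuts paths into blocks, and Section~\ref{sec_sym} derives the random walk representation. Theorem~\ref{thm_straight} is proved in Section~\ref{sec_straight}. Section~\ref{sec_high} treats $d\geq4$. Section~\ref{sec_coal} contains the coalescence estimates, which Section~\ref{sec_low} applies to $d\leq3$.

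\section{The exploration process}\label{sec_expl}

The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. A quantity is \emph{negligible} if it is $O(s^{-k})$ for every $k$ as $s\to\infty$, uniformly in the other variables. We often use
\begin{equation}\label{eq_polar}
\|x-y\|^2=(\|x\|-\|y\|)^2+\|x\|\|y\|\|\hat x-\hat y\|^2\quad\text{and}\quad\|\hat x-\hat y\|\leq\frac{2\|x-y\|}{\|x\|}.
\end{equation}

Balls are open, and $B^0(x,r)\coloneqq B(x,r)\cap B(0,\|x\|)$. The \emph{path} of $x\neq0$ is $\pi_n\coloneqq\Psi^n(x)$. Put $R_n\coloneqq\|\pi_n\|$ and $\rho_n\coloneqq\|\pi_{n+1}-\pi_n\|$. The \emph{lens} of step $n$ is $B^0(\pi_n,\rho_n)$, and it contains no point of $\N$. The region \emph{explored} by a portion of the path is the union of the closures of its lenses. Define
\[H_n\coloneqq\bigcup_{k<n}B^0(\pi_k,\rho_k),\qquad r_n\coloneqq R_0\wedge\min_{k<n}(R_k-\rho_k),\qquad L_n\coloneqq R_n-r_n\geq0,\]
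and $\F_n\coloneqq\sigma(\pi_0,\dots,\pi_n,\N\setminus B(0,R_n))$. The \emph{history set} $H_n$ avoids $B(0,r_n)$.

To follow several paths together, we index them by a decreasing \emph{level} $s\in(0,\|x\|]$. Let $X_s=X_s(x)$ be the first $\pi_n$ with $R_n-\rho_n<s$, and let $Y_s=Y_s(x)$ be the first $\pi_n$ in $B(0,s)$. In words, $X_s$ is the first vertex whose lens meets $B(0,s)$. The closure of that lens contains the \emph{tip} $s\hat X_s$. One has $\|X_s\|\geq s$, and $X_t(X_s(x))=X_t(x)$ for $t\leq s$. Set
\[\A_s\coloneqq\sigma(\N\setminus B(0,s)),\qquad\B_s\coloneqq\sigma(\N\cap B(0,s)),\qquad\P_s\coloneqq\P(\,\cdot\mid\A_s).\]
The path up to $X_s$ is $\A_s$-measurable. Since $\P_s$ just integrates over $\N\cap B(0,s)$, estimates under $\P_s$ also apply to paths started at Poisson points outside $B(0,s)$.

We need the following version of the resampling property \cite[Proposition 2.1]{GS26}.

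\begin{Proposition}\label{prop_res}
Let $\omega$ be a unit Poisson process on a Borel set $D$. Consider finitely many paths with deterministic starting points. Each is run in the union of $\omega$ and of its own fixed locally finite subset of $D^c$, for a fixed number of steps or until it reaches $0$. Let $E$ be the union of the explored regions. Given these paths, $\omega\setminus E$ is a unit Poisson process on $D\setminus E$. The same holds for a path stopped at $X_s$, if the closure of $B^0(X_s,\|X_s\|-s)$ is added to $E$.
\end{Proposition}

\begin{proof}
Up to null sets, the paths take prescribed values exactly when these values obey certain deterministic constraints and $\omega\cap E$ consists of the prescribed non-initial vertices lying in $D$. This does not involve $\omega\setminus E$, so the multivariate Mecke equation \cite{LP} gives the claim.
\end{proof}

In particular, given $\F_n$, the process $\N\cap B(0,R_n)$ is Poisson on $B(0,R_n)\setminus H_n$. If $r_n-r_{n+1}>h$, then $h<r_n$ and the ball with diameter $[(r_n-h)\hat\pi_n,r_n\hat\pi_n]$ is empty. Hence
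\begin{equation}\label{eq_over}
\P(r_n-r_{n+1}>h\mid\F_n)\leq e^{-ch^d}.
\end{equation}
Let $\Gamma_s\coloneqq\{y\in\N:\|y\|\geq s,\ X_s(y)=y\}$. The case $n=0$ and the Mecke equation give, for $s\geq1$,
\begin{equation}\label{eq_Gamma}
\P(X_s(y)=y)\leq e^{-c(\|y\|-s)^d}\quad\text{and}\quad\E\#\Gamma_s\leq Cs^{d-1}.
\end{equation}
Every edge entering $B(0,s)$ starts in $\Gamma_s$, so all degrees are almost surely finite.

\section{Good steps}\label{sec_good}

Call step $n$ \emph{good} if
\[L_n\leq1,\qquad1<R_n-R_{n+1}<\sqrt2,\qquad\sqrt3<\rho_n<2.\]
A good step lands in $B(0,R_n-1)$, which $H_n$ avoids, and it leaves $L_{n+1}<1$. When $R_n\geq10$, the allowed positions of $\pi_{n+1}$ contain a ball of radius $1/10$. So there is $p=p(d)>0$ such that
\begin{equation}\label{eq_p}
\P(n\text{ is good}\mid\F_n)\geq p\quad\text{on }\{L_n\leq1,\ R_n\geq10\}.
\end{equation}

\subsection{Occurrence of good steps}

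The first lemma is a variant of \cite[Lemma 3.2]{GS26}.

\begin{Lemma}\label{lem_ball}
If $\rho\geq L_n\vee1$ and $s\coloneqq R_n-\rho\geq1$, then $B(s\hat\pi_n,1/5)\cap H_n=\emptyset$.
\end{Lemma}

\begin{proof}
Fix $k<n$ and set $Q(y)\coloneqq\|y-\pi_k\|^2-\rho_k^2$ and $m\coloneqq R_k-s$. Then $m\geq\rho\geq1$, and $m\geq\rho_k$ because $s\leq r_n$. Thus $Q(0)\geq s(s+2m)$. Also $Q(\pi_n)\geq0$, since lenses are empty. As $Q(y)-\|y\|^2$ is affine,
\[Q(s\hat\pi_n)=\frac{\rho}{R_n}Q(0)+\frac s{R_n}Q(\pi_n)-s\rho\geq\frac{s\rho}{s+\rho}(2m-\rho)\geq\frac m2\geq\frac{2\rho_k}5+\frac1{25}.\]
This says that $\|s\hat\pi_n-\pi_k\|\geq\rho_k+1/5$.
\end{proof}

We measure the waiting time for a good step by the decrease of $r_n$.

\begin{Lemma}\label{lem_wait}
Let $h\geq0$. On $\{r_n-h\geq10\}$, the probability given $\F_n$ that no step $k\geq n$ with $r_k\geq r_n-h$ is good is at most $2e^{-ch}$.
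\end{Lemma}

\begin{proof}
Put $a\coloneqq r_n-h$, $\zeta\coloneqq\min\{k\geq n:r_k<a\}$ and $D_k\coloneqq r_k-(r_{k+1}\vee a)$, so that $\sum_{n\leq k<\zeta}D_k=h$. Let $A\coloneqq(1-p/2)^{-1}\leq2$. Let $U_k\coloneqq1$ if $L_k\leq1$, and $U_k\coloneqq A$ otherwise. We claim that, for a small constant $\kappa>0$,
\begin{equation}\label{eq_super}
\E[U_{k+1}e^{\kappa D_k}\1_{k\text{ not good}}\mid\F_k]\leq U_k\quad\text{on }\{n\leq k<\zeta\}.
\end{equation}
Optional stopping at $\zeta$ then bounds the probability in the statement by $Ae^{-\kappa h}$.

By \eqref{eq_over}, $\E[e^{\kappa D_k}\mid\F_k]\leq1+p/2$ for small $\kappa$. If $L_k\leq1$, \eqref{eq_p} therefore bounds the left side of \eqref{eq_super} by $A(1-p/2)=1$.

Suppose $L_k>1$. The conditional density of $\pi_{k+1}$ at $y\in B^0(\pi_k,R_k)\setminus H_k$ is $\P(\rho_k>\|y-\pi_k\|\mid\F_k)$. For $0<u<r_k-a$, consider the part of the sphere $\partial B(\pi_k,L_k+u)$ within distance $1/5$ of $(r_k-u)\hat\pi_k$. Its area is at least a constant $c_0$, and it avoids $H_k$ by Lemma~\ref{lem_ball}. Landing there gives $D_k=u$ and $L_{k+1}\leq1/5$. With $I\coloneqq\int_0^\infty e^{\kappa u}\P(D_k>u\mid\F_k)\,\mathrm du$, we obtain
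\[\E[e^{\kappa D_k}\1_{L_{k+1}\leq1}\mid\F_k]\geq c_0I\quad\text{and}\quad\E[e^{\kappa D_k}\mid\F_k]=1+\kappa I.\]
The left side of \eqref{eq_super} is thus at most $A(1+\kappa I)-(A-1)c_0I$, which is at most $A$ for small $\kappa$.
\end{proof}

\subsection{Blocks}

Fix a \emph{base level} $s\leq\|x\|$. Let $n_0<n_1<\cdots$ be the good steps with $R_n<s$. Once they are exhausted, let $n_j$ be the hitting time of $0$. Put $Z_j\coloneqq\pi_{n_j}$ and $Z_{-1}\coloneqq X_s$. \emph{Block} $j\geq-1$ is the path from $Z_j$ to $Z_{j+1}$, and $\Lambda_j$ is the sum of its edge lengths. We also write $\lambda_s(x)$ for $\Lambda_{-1}$. Restarting the path at $X_s$ does not alter the later values of $r_n$, so $x$ and $X_s(x)$ have the same blocks.

For $j\geq0$ let $\G_j\coloneqq\F_{n_j+1}$, which contains $\A_s$. Note that $\|Z_{j+1}\|<\|Z_j\|-1$ when $j\geq0$ and $Z_j\neq0$. Set $\gamma\coloneqq1/(2d+6)$.

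\begin{Proposition}\label{prop_blocks}
For all $j\geq0$ and $M\geq0$,
\begin{itemize}
\item[\textnormal{(a)}] $\P(\|Z_j\|-\|Z_{j+1}\|>M\mid\G_j)\leq Ce^{-cM}$,
\item[\textnormal{(b)}] $\P(\Lambda_j>M\mid\G_j)\leq C\exp(-M^{2\gamma})$,
\item[\textnormal{(c)}] $\P(\lambda_s(x)>M)\leq C\exp(-M^{2\gamma})$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $n$ be a stopping time with $L_n\leq1$. Let $n'$ be the first good step from $n$ on, or the hitting time of $0$ if there is none. Lemma~\ref{lem_wait} with $h=M-11$ gives $\P(R_n-R_{n'}>M\mid\F_n)\leq Ce^{-cM}$.

Let $K\geq2$ be an integer and $m\coloneqq K^{d+1}$. If $R_n-R_{n'}\leq K-1$, then $\rho_k\leq R_k-r_{n'}\leq K$ for $n\leq k<n'$. If moreover the path from $\pi_n$ to $\pi_{n'}$ is longer than $2K^{d+2}$, it contains a chain of $m$ Poisson points issued from $\pi_n$, with decreasing norms in $[R_n-K,R_n)$ and consecutive distances at most $K$. In polar coordinates, the conditional mean number of such chains is at most $(CK^{d-1})^mK^m/m!\leq Ce^{-K}$. Hence the length from $\pi_n$ to $\pi_{n'}$ has conditional tail at most $C\exp(-cM^{1/(d+2)})$. Taking $n=n_j+1$ gives (a) and (b).

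For (c), cut the whole path of $x$ at its good steps. Every piece obeys the last tail bound, including the first since $L_0=0$. A good step with $R_n\geq s+1$ has $r_n\geq s$, so it does not come after $X_s$. Thus block $-1$ is covered by at most two pieces, each starting at norm at least $s$ and ending at norm less than $s+1$. For each integer $i\geq0$, at most two pieces start at a norm in $[s+i,s+i+1)$, and they need length at least $i-1$ to end below $s+1$. The probability in (c) is therefore at most $\sum_{i\geq0}C\exp(-c\max\{M/2,i-1\}^{1/(d+2)})$.
\end{proof}

For $j\geq0$ with $Z_{j+1}\neq0$, put $\alpha_j\coloneqq\|\hat Z_{j+1}-\hat Z_j\|$. Block $j$ is \emph{short} if $n_{j+1}=n_j+1$ and $\|Z_j\|\geq20$. By \eqref{eq_polar},
\begin{equation}\label{eq_alpha}
\alpha_j\leq\frac{2\Lambda_j}{\|Z_j\|}\ \text{ always,}\qquad\frac1{\|Z_j\|}\leq\alpha_j\leq\frac2{\|Z_j\|}\ \text{ for short blocks.}
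\end{equation}
By the \emph{shell} $[a,b]$ we mean the set $\{y:a\leq\|y\|\leq b\}$.

\begin{Lemma}\label{lem_short}
Let $20\leq t<t+\ell\leq s$. Outside an event of $\P_s$-probability at most $Ce^{-c\ell}$, either $\|Z_0\|<t+\ell/2$, or at least $c\ell$ short blocks have both endpoints in the shell $[t,t+\ell]$.
\end{Lemma}

\begin{proof}
Let $i\geq0$ be the first index with $\|Z_i\|\leq t+\ell$. Summing Proposition~\ref{prop_blocks}(a) over the unit intervals above $t+\ell$ bounds the probability of $\{i\geq1,\ \|Z_i\|<t+\ell/2\}$ by $Ce^{-c\ell}$. By the exponential Markov inequality, the same bound holds for $\{\|Z_i\|-\|Z_{i+N}\|>\ell/2\}$ if $N=\lfloor c_1\ell\rfloor$ with $c_1$ small. Finally, by \eqref{eq_p}, block $j$ is short with probability at least $p$ given $\G_j$ on $\{\|Z_j\|\geq20\}$. A binomial tail bound for these $N$ blocks concludes.
\end{proof}

We say that the path is \emph{$M$-regular on $[t,s]$} if, with base level $s$, one has $\Lambda_j\leq M$ for $-1\leq j\leq s-t$. It is \emph{$M$-tame at level $s$} if
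\[\P_s(\lambda_s(x)>M)\leq\exp(-M^\gamma),\]
which is an $\A_s$-measurable condition. We mostly take $M=M_s\coloneqq(\log s)^{2/\gamma}$. By Proposition~\ref{prop_blocks}, $M_s$-regularity on $[t,s]$ fails with negligible probability. The same holds under $\P_s$ if the path is $M_s$-tame at level $s$.

\begin{Lemma}\label{lem_reg}
Suppose the path is $M$-regular on $[t,s]$. If $y,y'$ have norms at least $t$ and lie in the region explored from $X_s$ on, then $\|y-y'\|\leq M\big(\big|\|y\|-\|y'\|\big|+4\big)$.
\end{Lemma}

\begin{proof}
The region explored by block $i$ lies within $\Lambda_i$ of $Z_i$, and in the shell $[\|Z_{i+1}\|-1,\|Z_i\|]$. Let $y,y'$ belong to blocks $i\leq j$. Since the norms $\|Z_0\|,\|Z_1\|,\dots$ are $1$-separated, $j\leq s-t$ and $j-i\leq|\|y\|-\|y'\||+2$. Moreover $\|y-y'\|\leq M(j-i+2)$.
\end{proof}

\section{Symmetrization decomposition}\label{sec_sym}

\subsection{The walk of directions}

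An \emph{isotropic walk} with steps $(\alpha_j)$ is a Markov chain $(\theta_j)$ on $\Sp$ in which $\theta_{j+1}$ is uniform on $\{\theta:\|\theta-\theta_j\|=\alpha_j\}$. Let $\I$ be generated by $\A_s$, the path up to $Z_0$, and the Gram matrix of the vertices of each block $j\geq0$. In words, $\I$ knows each of these blocks up to an orthogonal map. It determines all $R_n$, $\rho_n$, $\Lambda_j$ and $\alpha_j$. The next statement is modeled on \cite[Proposition 4.2]{GS26}.

\begin{Proposition}\label{prop_sym}
Let $j\geq0$. Given $\I$ and the path up to $Z_j\neq0$, the law of the rest of the path is invariant under the orthogonal maps fixing $Z_j$. In particular, given $\I$, the directions of the nonzero points $Z_0,Z_1,\dots$ form an isotropic walk with steps $(\alpha_j)$.
\end{Proposition}

\begin{proof}
Fix $k$ and an $\F_k$-measurable orthogonal map $O$ fixing $\pi_k$. On $\{L_k\leq1\}$, apply $O$ to the points of $\N$ in $B(0,R_k-1)$. This ball avoids $H_k$, so the operation preserves the law of $\N$ given $\F_k$. It also preserves norms and distances to $\pi_k$, hence the event that $k$ is good.

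On that event $\pi_{k+1}$ lies in the ball, and the path after $\pi_k$ is replaced by its image under $O$. All $R_n$ and $\rho_n$ are unchanged, and so are the good steps. Thus the operation preserves $\{n_j=k\}$ and, on this event, all the data generating $\I$. Average over $O$ and sum over $k$.
\end{proof}

\begin{Lemma}\label{lem_walk}
Let $(\theta_j)_{0\leq j\leq n}$ be an isotropic walk with deterministic starting point and steps.
\begin{itemize}
\item[\textnormal{(a)}] If $\sum_j\alpha_j^2\leq v$, then $\E\|\theta_n-\theta_0\|^2\leq v$ and $\P(\max_j\|\theta_j-\theta_0\|>v+a)\leq2de^{-a^2/(2dv)}$.
\item[\textnormal{(b)}] Suppose that at least $N$ steps lie in $[\alpha,4\alpha]$, where $N$ is large and $\sigma\coloneqq\alpha\sqrt N\leq1$. Then $\P(\|\theta_n-\xi\|\leq a)\leq C(a/\sigma)^{d-1}$ for all $\xi\in\Sp$ and $a\geq\alpha$. If $d\geq3$, then $\theta_n$ has a density which is bounded by $C\sigma^{1-d}$ and is $C\sigma^{-d-1}$-Lipschitz.
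\end{itemize}
\end{Lemma}

\begin{proof}
The vectors $\theta_{j+1}-(1-\alpha_j^2/2)\theta_j$ are martingale differences of norm at most $\alpha_j$. Thus $\E\|\theta_n-\theta_0\|^2=2-2\prod_j(1-\alpha_j^2/2)\leq v$, and the maximal Azuma inequality in each coordinate completes (a).

For (b), let $\phi_j\asymp\alpha_j$ be the angle of step $j$. Note that $\alpha\leq N^{-1/2}$ is small. If $d=2$, the $k$-th Fourier coefficient of the law of $\theta_n$ has modulus $\prod_j|\cos k\phi_j|\leq e^{-ck^2\sigma^2}$ for $|k|\leq K\coloneqq\lfloor1/(8\alpha)\rfloor$. The Fej\'er kernel of order $K$ is nonnegative, and exceeds $cK$ within distance $\alpha$ of its center. Integrating it gives $\P(\|\theta_n-\xi\|\leq\alpha)\leq C\alpha/\sigma$. Larger $a$ follow by covering.

Let $d\geq3$. A step of angle $\phi$ multiplies spherical harmonics of degree $k$ by $P_k(\cos\phi)$, where $P_k$ is the Gegenbauer polynomial of index $(d-2)/2$ normalized by $P_k(1)=1$. One has $P_k'(1)=k(k+d-2)/(d-1)$. On $[-1,1]$, $|P_k|\leq1$, so that $|P_k'|\leq k^2$ and $|P_k''|\leq k^4$ by Markov's polynomial inequality. We claim that for all sufficiently small $\phi$ and all $k$,
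\[|P_k(\cos\phi)|\leq(1+ck^2\phi^2)^{-1/8}.\]
For small $k\phi$, this is Taylor's formula at $1$. For large $k\phi$, it follows from $|P_k(\cos\phi)|\leq C(k\phi)^{-(d-2)/2}$ \cite[Theorem 7.32.2]{Sz}. In between, use the Mehler--Heine formula \cite[Theorem 8.1.1]{Sz}: $P_k(\cos(z/k))\to\E e^{izU}$ locally uniformly, where $U$ is a coordinate of a uniform point of $\mathbb S^{d-2}$. The limit has modulus less than $1$ for real $z\neq0$, since $U$ has a density.

By the claim and Bernoulli's inequality, $b_k\coloneqq\prod_jP_k(\cos\phi_j)$ satisfies $|b_k|\leq(1+ck^2\sigma^2)^{-d-1}$. The density of $\theta_n$ is $\sum_kh_kb_kP_k(\theta_0\cdot\theta)$, where $h_k\leq C(k+1)^{d-2}$ is the dimension of the space of harmonics of degree $k$. Summing with $|P_k|\leq1$ and $|P_k'|\leq k^2$ gives both bounds.
\end{proof}

By \eqref{eq_alpha}, when $\ell\leq t$ the short blocks of Lemma~\ref{lem_short} allow us to apply (b) with $\alpha=1/(2t)$ and $\sigma\asymp\sqrt\ell/t$.

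\subsection{Fluctuation control}

For $\|x\|=s$, let $\dev(x)$ be the supremum of $\|\hat y-\hat x\|$ over the region explored from $x$ to $Y_{s/4}(x)$. Set $\dev(x)\coloneqq\infty$ if that region meets $B(0,s/8)$.

\begin{Proposition}\label{prop_fluct}
Let $s$ be large.
\begin{itemize}
\item[\textnormal{(a)}] If $\|x\|=s$ and $a>0$, then $\P(\dev(x)>a/\sqrt s)$ is at most $Ce^{-ca^2}$ plus a negligible term.
\item[\textnormal{(b)}] If the path is $M_s$-tame at level $s$ and $\sqrt s\leq t\leq s$, then $\E_s\|\hat X_t-\hat X_s\|^2\leq C/t$.
\end{itemize}
\end{Proposition}

\begin{proof}
Take base level $s$ and $M=M_s$. At a negligible cost, we restrict to the $\I$-measurable event that the path is $M$-regular on $[1,s]$.

For (a), let $J\leq s$ be the first index with $\|Z_J\|<s/4$. The region defining $\dev(x)$ lies within $M$ of $\{x,Z_0,\dots,Z_{J-1}\}$, so $\dev(x)\leq\max_{0\leq j\leq J}\|\hat Z_j-\hat Z_0\|+CM/s$. By \eqref{eq_alpha},
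\[\sum_{0\leq j<J}\alpha_j^2\leq\frac{64}{s^2}\sum_{0\leq j\leq s}(\Lambda_j\wedge M)^2.\]
The terms of the last sum have bounded conditional means. By Azuma's inequality, the right side is at most $C/s$ outside an event of probability $e^{-cs/M^4}$. Now condition on $\I$ and apply Lemma~\ref{lem_walk}(a).

For (b), let $J$ be the first index with $\|Z_J\|<t$. Lemma~\ref{lem_reg} gives $\|\hat X_s-\hat Z_0\|+\|\hat X_t-\hat Z_J\|\leq CM^2/t\leq t^{-1/2}$. By Lemma~\ref{lem_walk}(a), \eqref{eq_alpha} and Proposition~\ref{prop_blocks}(b), the contribution of $\|\hat Z_J-\hat Z_0\|^2$ is at most
\[C\,\E_s\sum_{j\geq0}\|Z_j\|^{-2}\1_{\|Z_j\|\geq t}\leq C\sum_{i\geq0}(t+i)^{-2}\leq C/t.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{thm_straight}}\label{sec_straight}

\begin{proof}[Upper bound]
Let $f(t)\coloneqq\sqrt{\log t/t}$. For a large constant $A$, Proposition~\ref{prop_fluct}(a) gives $\P(\dev(x)>Af(\|x\|))\leq C\|x\|^{-d-1}$ for large $\|x\|$. By the Mecke equation, almost surely $\dev(x)\leq Af(\|x\|)$ for all but finitely many $x\in\N$.

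Let $u$ have large norm and $v\in V_u$. Define $v_0\coloneqq v$ and $v_{i+1}\coloneqq Y_{\|v_i\|/4}(v_i)$, and let $m$ be such that $u$ lies on the path from $v_m$ to $v_{m+1}$. Then $\|v_i\|\geq4^{m-i}\|u\|$ for $i\leq m$, so
\[\|\hat v-\hat u\|\leq A\sum_{k\geq0}f(4^k\|u\|)\leq Cf(\|u\|).\qedhere\]
\end{proof}

In particular Proposition~\ref{prop_HN} applies, and a branch through $u$ has its direction within $\spr(u)$ of $\hat u$.

\begin{proof}[Lower bound]
Let $\|x\|=s$ be large and $q\coloneqq\lfloor\varepsilon\log s\rfloor$. Cut the shell $[s/2,3s/4]$ into $q$ shells of equal width. With probability at least $1/2$, each contains $cs/q$ short blocks. Condition on $\I$ and assume this. The walk of directions then contains $q$ consecutive stretches to which Lemma~\ref{lem_walk}(b) applies with $\sigma\asymp(qs)^{-1/2}$.

Let $e$ be a unit vector orthogonal to the start of the first stretch. A stretch starting at $\theta$ ends at $\theta'=\theta\cos\phi+\eta\sin\phi$, where $\eta$ is a uniform unit vector of $\theta^\perp$, independent of $\phi$. Call it successful if
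\[\phi\geq\delta\coloneqq c_1(qs)^{-1/2}\quad\text{and}\quad\eta\cdot e\geq\tfrac34\sqrt{1-(\theta\cdot e)^2}.\]
For small $c_1$, this has conditional probability at least a constant $c_0>0$. If a successful stretch has $\phi\leq1$ and $|\theta\cdot e|\leq1/4$, then
\[\theta'\cdot e-\theta\cdot e\geq\tfrac12\sin\phi-\tfrac18\phi^2\geq\delta/4.\]
If either condition fails, two positions of the walk are at least $1/4$ apart. So when all stretches succeed, the path visits two Poisson points $v,u$ of the shell $[s/2,s]$, in this order, with $\|\hat v-\hat u\|\geq q\delta/4$.

Let $E(x)$ be the event that such $v,u$ exist and that the region explored up to $u$ lies in the cone $\{y:\|\hat y-\hat x\|\leq s^{-1/3}\}$. For a small constant $\varepsilon$, Proposition~\ref{prop_fluct}(a) gives $\P(E(x))\geq c_0^q/2-s^{-1}\geq s^{-1/8}$. The event depends only on the points of $\N$ in the cone. Choose $\lfloor s^{1/4}\rfloor$ starting points with disjoint cones. By independence and the Borel--Cantelli lemma, almost surely one of these events occurs for every large $s=2^k$. It provides a vertex $u$ of norm in $[s/2,s]$ with $\spr(u)\geq cf(s)$.
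\end{proof}

\section{Infinite branches in dimensions $d\geq4$}\label{sec_high}

In this section $d\geq4$, $s=2^k$ is large, and $M=M_s$. Let $\mu_s^x$ be the law of $Y_s(x)$ given $\B_s$, and put
\[\delta_s\coloneqq M^{2d+1}s^{-(d-3)/2}.\]
We show that the atoms of $\mu^x_s$ are at most $\delta_s$, and that revealing further shells hardly increases them.

\subsection{Smoothness of the entrance law}

\begin{Lemma}\label{lem_smooth}
Let $R\geq4s$ and $\xi,\xi'\in\Sp$.
\begin{itemize}
\item[\textnormal{(a)}] For $t\in[s,2s]$, one has $\P(\|\hat X_t(R\xi)-\xi'\|\leq3M^2/s)\leq CM^{2d}s^{-(d-1)/2}$.
\item[\textnormal{(b)}] Almost surely, $\|\mu_s^{R\xi}-\mu_s^{R\xi'}\|_{\mathrm{TV}}\leq s^d\|\xi-\xi'\|+s^{-d}$.
\end{itemize}
\end{Lemma}

\begin{proof}
For (a), take base level $2t$ and let $J$ be the last index with $\|Z_J\|\geq t$. Outside an event of $\I$ of negligible probability, the path is $M$-regular on $[t/2,2t]$ and has $ct$ short blocks in the shell $[t,2t]$. Then $\|\hat Z_J-\hat X_t\|\leq CM^2/s$ by Lemma~\ref{lem_reg}, and Lemma~\ref{lem_walk}(b) applies to $\hat Z_J$ with $\sigma\asymp s^{-1/2}$.

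For (b), stop the path of $R\xi$ at $X_s$. Let $W$ be its portion starting at its last good step, or the whole stopped path if there is none. The lenses preceding $W$ avoid $B(0,\|X_s\|)$. By Proposition~\ref{prop_res}, the law of $\N\cap B(0,\|X_s\|)\setminus B(0,s)$ given the stopped path is therefore a function of $W$ alone. These objects are independent of $\B_s$, and together with $\N\cap B(0,s)$ they determine $Y_s$. Let $O$ be a rotation with $O\xi=\xi'$ and $\|O-\mathrm{Id}\|=\|\xi-\xi'\|$. By isotropy, it suffices to bound the total variation distance between the laws of $W$ and $OW$.

Take base level $3s$. Outside an event of $\I$ of negligible probability, there are $cs$ short blocks in the shell $[2s,3s]$. In that case $W$ is an initial portion of a later block $J$, and both $J$ and the Gram matrix of $W$ are $\I$-measurable. Given $\I$, the direction $\hat Z_J$ has a $Cs^{(d+1)/2}$-Lipschitz density $g$. By Proposition~\ref{prop_sym}, $W$ has density $g(\hat Z_J)$ with respect to the invariant probability measure on its orbit under the orthogonal group. For $OW$, the function $g$ is replaced by $g\circ O^{-1}$. The bound follows.
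\end{proof}

\subsection{Revealing one shell}

The next proof uses that independent explorations are unlikely to read the same part of the configuration. This principle comes from the study of Boolean functions with low revealment \cite{BSW}.

\begin{Proposition}\label{prop_shell}
Let $\|x\|\geq4s$, and let $A$ be a $\B_s$-measurable set of vertices of $B(0,s)$. Outside an event of negligible probability, $\max_u\mu_s^x(\{u\})\leq\delta_s$ and
\[\P(Y_s(x)\in A\mid\B_{2s})\leq(1+k^{-2})\big(\mu_s^x(A)+\delta_s\big).\]
\end{Proposition}

\begin{proof}
Let $G$ be the event that the path is $M$-regular on $[s/2,2s]$. By Markov's inequality, both $b\coloneqq\P(G^c\mid\B_s)$ and $\P(G^c\mid\B_{2s})$ are at most $\delta_s/4$ outside an event of negligible probability. On $G$, one has $\|\hat Y_s-\hat X_s\|\leq3M^2/s$. Since $X_s$ is independent of $\B_s$, the first claim follows from Lemma~\ref{lem_smooth}(a).

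Put $F\coloneqq\P(G,\,Y_s\in A\mid\B_{2s})$, $m\coloneqq k^4$ and $D\coloneqq B(0,2s)\setminus B(0,s)$. Run $m$ paths from $x$, in configurations that coincide in $B(0,2s)$ and are independent outside. Call a path successful if it satisfies $G$ and $Y_s\in A$. Then $\E[F^m\mid\B_s]$ is the conditional probability that all are successful.

Condition on $\B_s$ and on the first $i<m$ paths with their outer configurations, and suppose these paths are successful. Let $E$ be the part of $D$ that they explore. Replace the points in $E$ by an independent Poisson sample, and let $\tilde\pi$ be the resulting version of path $i+1$. By Proposition~\ref{prop_res}, $\tilde\pi$ has the law of the path of $x$ given $\B_s$. It coincides with path $i+1$ unless its explored region meets $E$.

Suppose it does, and that $\tilde\pi$ satisfies $G$. By Lemma~\ref{lem_reg}, at some integer level $t\in[s,2s)$, its tip is within $10M$ of the tip of an earlier path. As $X_t$ is independent of $\B_s$, Lemma~\ref{lem_smooth}(a) bounds the probability of this by $Cms\,M^{2d}s^{-(d-1)/2}\leq\delta_s/2$. Therefore
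\[\E[F^m\mid\B_s]\leq\big(\mu_s^x(A)+b+\delta_s/2\big)^m.\]
So $F$ exceeds $(1+k^{-2})(\mu_s^x(A)+b+\delta_s/2)$ with probability at most $(1+k^{-2})^{-m}\leq e^{-k^2/2}$, which is negligible. Adding $\P(G^c\mid\B_{2s})$ gives the second claim.
\end{proof}

\subsection{Proof of Theorems \ref{thm_main} and \ref{thm_count} for $d\geq4$}

\textbf{Step 1: a bound for all directions.} For each $k$, fix a $2^{-2dk}$-net $\Xi_k$ of $\Sp$ with at most $2^{Ck}$ points. Let $K\geq k_0$ and $R\coloneqq2^{K+2}$. For $k_0\leq j\leq k\leq K$ and a vertex $u\in B(0,2^j)$, set
\[q_k^\xi(j,u)\coloneqq\P(Y_{2^j}(R\xi)=u\mid\B_{2^k}).\]
This is the $\mu_{2^k}^{R\xi}$-measure of a $\B_{2^k}$-measurable set that does not depend on $\xi$. By Lemma~\ref{lem_smooth}(b), moving $\xi\in\Xi_K$ to the nearest point of $\Xi_k$ changes $q_k^\xi$, and also $q_{k+1}^\xi$ if $k<K$, by at most $C2^{-dk}\leq\delta_{2^k}/2$.

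At each scale $k$, apply Proposition~\ref{prop_shell} to all points of $\Xi_k$, all $j\leq k$, and all $u$, enumerated by increasing norm. There are at most $2^{(d+1)k}$ such vertices, except with negligible probability. We obtain an event $\Omega(k_0,K)$, whose probability tends to $1$ as $k_0\to\infty$ uniformly in $K$, on which
\[q_j^\xi(j,u)\leq2\delta_{2^j}\quad\text{and}\quad q_{k+1}^\xi(j,u)\leq(1+k^{-2})\big(q_k^\xi(j,u)+2\delta_{2^k}\big)\]
for all $\xi\in\Xi_K$, $k_0\leq j\leq k<K$ and $u$. Since $d\geq4$, the sequence $\delta_{2^k}$ eventually decays geometrically. Hence
\begin{equation}\label{eq_atoms}
q_K^\xi(j,u)\leq C\delta_{2^j}.
\end{equation}
By Proposition~\ref{prop_fluct}(a) and Markov's inequality, we may also require on $\Omega(k_0,K)$ that, for all $\xi\in\Xi_K$, the measure $\mu_{2^K}^{R\xi}$ gives mass at least $1/2$ to
\[T_K(\xi)\coloneqq\{y:\|y\|\geq R/8,\ \|\hat y-\xi\|\leq R^{-1/3}\}.\]
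By Fatou's lemma, almost surely there is $k_0$ such that $\Omega(k_0,K)$ holds for infinitely many $K$. Fix such a realization, on which the tree is also straight with finite degrees.

\textbf{Step 2: passage to the limit.} Let $\xi\in\Sp$ be arbitrary. Along these values of $K$, choose $\xi_K\in\Xi_K$ tending to $\xi$, and let $\nu_K$ be $\mu_{2^K}^{R\xi_K}$ conditioned on $T_K(\xi_K)$. Identify each vertex with the path joining it to $0$. The finite and infinite paths from $0$ form a compact metric space, in which two paths are close when they share a long initial segment. Let $\nu$ be a subsequential weak limit of $\nu_K$.

A point of the support of $\nu$ is a subsequential limit of vertices $y_K\in T_K(\xi_K)$, so it is an infinite branch. If $u\neq0$ lies on it, then $y_K\in V_u$ infinitely often, whence $\|\hat u-\xi\|\leq\spr(u)$. The branch therefore has direction $\xi$.

The set of paths whose outermost vertex in $B(0,2^j)$ is $u$ is open and closed. By \eqref{eq_atoms}, its $\nu$-measure is at most $2C\delta_{2^j}$ for all $j\geq k_0$. Thus $\nu$ has no atoms. Its support is a nonempty perfect compact set, which has the cardinality of the continuum. This proves Theorem~\ref{thm_main}(iii).

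The same bound gives $\chi_{2^j}(\xi)\geq c/\delta_{2^j}$. As $\chi_r(\xi)$ is non-decreasing in $r$, we get $\inf_\xi\chi_r(\xi)\geq r^{(d-3)/2-o(1)}$. Finally, take $r^{(d-1)/2-o(1)}$ directions at mutual distance at least $r^{-1/2}\log r$. By Theorem~\ref{thm_straight}, their branches cross the sphere of radius $r$ through disjoint sets of edges when $r$ is large. Hence $\chi_r\geq r^{d-2-o(1)}$.\qed

\section{Coalescence in dimensions $2$ and $3$}\label{sec_coal}

From now on $d\in\{2,3\}$, and the levels $s,t,u$ are integers. For a family of paths, let $\Delta_t$ be the largest distance between their tips $t\hat X_t^i$. Two paths are \emph{$M$-close at level $t$} if both are $M$-tame at that level and their tips are within $M^3$. They have \emph{merged by level $t$} if $X_t^1=X_t^2$.

\subsection{Close encounters}

The martingales in Step 2 below are classical for independent random walks. Lyapunov functions are used for the Directed Spanning Forest in \cite{GS25}.

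\begin{Lemma}\label{lem_enc}
Let $M$ be large, $M^2\leq\ell\leq\min\{t,s-t\}$ and $s-t\leq\exp(M^\gamma)$. Consider $k$ paths that are $M$-tame at level $s$, and put $\Delta\coloneqq\Delta_s+M$ and $\Sigma\coloneqq s\sqrt\ell/t$. The $\P_s$-probability that no two of them are $M/2$-close at any level in $[t,s]$ is at most $C\exp(-M^\gamma)$ plus
\[\begin{cases}(\log\Delta+C)/\log\Sigma&\text{if $d=3$ and $k=2$,}\\
C(\Delta/\Sigma)^{1/2}&\text{if $d=2$, $k=2$ and $t\geq s/2$,}\\
C(\Delta/\Sigma)^2&\text{if $d=2$ and $k=3$.}\end{cases}\]
\end{Lemma}

\begin{proof}
\textbf{Step 1: independent copies.} Work given $\A_s$. Complete the outer configuration by $k$ independent Poisson processes in $B(0,s)$, obtaining $\N^1,\dots,\N^k$. Let $\tilde\pi^i$ be the path of $X_s^i$ in $\N^i$, and $E_i$ its explored region. Build $\N\cap B(0,s)$ by using $\N^i$ on $E_i\setminus\bigcup_{j<i}E_j$ for $i<k$, and $\N^k$ elsewhere. By Proposition~\ref{prop_res} and backward induction on $i$, this is a Poisson process. Let $\pi^i$ be the path of $X_s^i$ in $\N$.

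Let $G$ be the event that all $2k$ paths satisfy $\Lambda_{-1}\leq M$ and $\Lambda_j\leq M/4$ for $0\leq j\leq s-t$, and that each $\tilde\pi^i$ has at least $c\ell$ short blocks in the shell $[t+\ell/2,t+\ell]$. By tameness, Proposition~\ref{prop_blocks} and Lemma~\ref{lem_short}, $\P_s(G^c)\leq C\exp(-M^\gamma)$.

\textbf{Step 2: the walks meet.} Condition on the $\sigma$-fields $\I$ of the paths $\tilde\pi^i$, and assume the conditions of $G$ that concern them. Their directions are independent isotropic walks. We move the walks one at a time. At time $n$ we move the one whose current vertex has the largest norm, denoted by $a_n$, and we continue as long as $a_n\geq t+\ell/2$. The order of the moves and their number $N$ are deterministic. At time $n$, all current norms lie in $[a_n-M,a_n]$, and the step is at most $M/(2a_n)$.

Let $\tau$ be the first $n<N$ at which two walks are within $2M/a_n$, with $\tau\coloneqq N$ if there is none. We bound $q\coloneqq\P(\tau=N)$, and may assume $\tau>0$. The initial distances are at most $4\Delta/s$, and all distances stay at least $M/s$ up to time $\tau$. Lemma~\ref{lem_walk}(b) applies to each walk at time $N$, with $\sigma\asymp\Sigma/s$. When $k=2$, let $D_n$ be the distance between the walks.

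Let $d=3$. The function $\theta\mapsto\log\|\theta-\theta'\|$ has Laplacian $-1/2$ on $\mathbb S^2\setminus\{\theta'\}$. So $\log(sD_{n\wedge\tau}/M)$ is a nonnegative supermartingale, and
\[q\log\frac\Sigma M\leq\log\frac{4\Delta}M+\E\log^+\frac{\Sigma}{sD_N}\leq\log\frac\Delta M+C\]
by the density bound. Adding $q\log M\leq\log M$ gives $q\leq(\log\Delta+C)/\log\Sigma$.

Let $d=k=2$. The chord $2\sin(\phi/2)$ is concave in $\phi\in(0,2\pi)$, so $D_{n\wedge\tau}$ is a supermartingale. With $a\coloneqq\sqrt{\Delta\Sigma}/s\geq1/t$, we get $q\leq D_0/a+\P(D_N\leq a)\leq C(\Delta/\Sigma)^{1/2}$.

Let $d=2$ and $k=3$. We may assume $\Delta\leq\Sigma$, so that the walks start in a short arc. Lift their angles to $\R$. The two gaps $g_n,g_n'$ start below $C\Delta/s$ and remain positive up to time $\tau$. If $Q_n$ is the sum of the squared angular steps of the middle walk, then $g_ng_n'+Q_n$ is a martingale. Thus $qQ_N\leq g_0g_0'$. Since $Q_N\geq c(\Sigma/s)^2$, we get $q\leq C(\Delta/\Sigma)^2$.

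\textbf{Step 3: the true paths meet.} Assume $G$ and $\tau<N$. Two of the current vertices at time $\tau$ are within $3M$. By Lemma~\ref{lem_reg}, the corresponding tips at level $\lfloor a_\tau\rfloor$ are within $3M^2$. Let $u\geq\lfloor a_\tau\rfloor$ be the largest level in $[t,s]$ at which two tips of the paths $\tilde\pi^i$ are within $3M^2$.

No point $y$ with $u\leq\|y\|<s$ lies in two regions $E_i$, since otherwise two tips would be within $10M$ at level $\lfloor\|y\|\rfloor+1$. Hence $\N$ agrees with $\N^i$ on $E_i\setminus B(0,u)$, and $\pi^i$ and $\tilde\pi^i$ have the same vertex $X_u$. At level $u'\coloneqq u-\lceil2M\rceil\in[t,s-2M]$, two tips of the true paths are therefore within $3M^2+2M(2M+5)\leq(M/2)^3$.

\textbf{Step 4: tameness.} Fix a true path and let $F\coloneqq\{\max_{0\leq j\leq s-t}\Lambda_j>M/4\}$, so that $\P_s(F)\leq C\exp(-2M^\gamma)$. Apply Doob's maximal inequality to the martingale $\P_v(F)$, as the integer $v$ decreases from $s$. Outside an event of $\P_s$-probability $C\exp(-M^\gamma)$, one has $\P_v(F)\leq\exp(-M^\gamma)$ for all $v\in[t,s]$.

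Let $v\in[t,s-2M]$. The event $\{\Lambda_{-1}\leq M\}$ depends only on the points within $M+2$ of $X_s$, so it belongs to $\A_v$. On it, $\|Z_0\|\geq v+1$. As in the proof of Proposition~\ref{prop_blocks}(c), $\lambda_v$ is then at most the total length of two blocks with indices in $[0,s-t]$, so that $\lambda_v>M/2$ implies $F$. On $G$ and outside the exceptional event, the path is thus $M/2$-tame at every such level, in particular at $u'$.
\end{proof}

\subsection{Merging}

Put $T(M)\coloneqq\exp(M^{\gamma/4})$, so that $T(M_s)=\exp(\sqrt{\log s})=s^{o(1)}$.

\begin{Lemma}\label{lem_glue}
There is $p_0>0$ with the following property. If $M$ is large and two paths are $M$-close at a level $s\geq10T(M)$, then with $\P_s$-probability at least $p_0$ they have merged by level $s-\lceil3T(M)\rceil$.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem_enc} with $\ell=s-t=\lfloor T(M)\rfloor$. Except with probability $CM^{-\gamma/4}\log M$, the paths are $M/2$-close at some level in $[s-T(M),s]$. The highest such level is a stopping time for the filtration $(\A_u)$, with $u$ decreasing. Restart there, and keep halving until the parameter $M'$ lies in $[m_0,2m_0)$, where $m_0$ is a large constant. The failure probabilities sum to at most $1/2$, and the total descent is at most $2T(M)$.

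Suppose that the paths are $M'$-close at a level $u\geq s-2T(M)$. Let $z\coloneqq u\hat X_u^1$ and $b\coloneqq2M'^3$. By tameness, with $\P_u$-probability at least $1/2$, the regions explored from $X_u^i$ to $Y_u^i$ lie in $B(z,b)$ for $i=1,2$. Given $\A_u$, this event depends only on $\N\cap B(z,b)$. Independently of it, the set $B(0,u)\cap B(z,3b)\setminus B(z,b)$ is empty with probability at least a constant.

Assume both events, and let $y^*$ be the point of least norm in $\N\cap B(0,u)\cap B(z,b)$. Any other point of this set is at distance less than $2b$ from $y^*$, and more than $2b$ from all vertices of $B(0,u)\setminus B(z,b)$. Its parent thus belongs to the same set. So both paths reach $y^*$, exploring only $B(z,3b)$ on the way. Since $3b\leq T(M)$, they have merged by the stated level.
\end{proof}

\begin{Proposition}\label{prop_coal}
Let $s$ be large and $s^{1/4}\leq\ell\leq\min\{t,s-t\}$. If $d=2$, assume also $t\geq s/2$. Two paths that are $M_s$-tame at level $s$ satisfy
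\[\P_s(X_t^1=X_t^2)\geq\frac c{\log s}\left(\log\frac{s\sqrt\ell/t}{\Delta_s+M_s}-C\right).\]
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lem_enc} with $M=M_s$, replacing $(t,\ell)$ by $(t+\lfloor\ell/2\rfloor,\ell/2)$. This changes $\Sigma$ by a bounded factor, and $\Sigma\leq s$. In both dimensions, the probability of becoming $M_s/2$-close is therefore bounded below by an expression of the stated form. Conclude with Lemma~\ref{lem_glue}, using $T(M_s)=o(\ell)$.
\end{proof}

\section{Proof of Theorems \ref{thm_main} and \ref{thm_count} for $d\leq3$}\label{sec_low}

Here \emph{tame at level $s$} means $M_s$-tame, and $w_s\coloneqq s^{-1/2}\log s$. By Markov's inequality, Proposition~\ref{prop_blocks}(c), \eqref{eq_Gamma} and the Mecke equation, the mean number of points of $\Gamma_s$ that are not tame at level $s$ is negligible. With Theorem~\ref{thm_straight}, this gives an almost surely finite $s_*\geq10$ such that
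\begin{equation}\label{eq_star}
\text{for all $s\geq s_*$, every $y\in\Gamma_s$ is tame at level $s$ and has $\spr(y)\leq w_s/3$.}
\end{equation}
For an infinite branch $\beta$, let $X_s(\beta)$ be the common value of $X_s(x)$ over the vertices $x$ of $\beta$ of large norm. It is well defined because $\Gamma_s$ is finite. Distinct branches have distinct $X_s$ for large $s$.

Fix $\xi\in\Sp$ and a level $R$. Call $y\in\Gamma_s$ \emph{admissible} at level $s$ if it is tame at that level and $\|\hat y-\xi\|\leq w_s$. Let $S_R$ be the set of admissible points of $\Gamma_R$. For $s<R$, let $S_s=S_s^{R,\xi}$ be the set of admissible points of $\{X_s(y):y\in S_{s+1}\}$, and put $N_s=N_s^{R,\xi}\coloneqq\#S_s$. In words, particles move toward the origin, merge, and are removed as soon as they are not admissible. The set $S_s$ is $\A_s$-measurable, and $N_s$ is non-decreasing in $s$ and non-increasing in $R$. By \eqref{eq_star},
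\begin{equation}\label{eq_contain}
X_s(\beta)\in S_s^{R,\xi}\quad\text{if $s_*\leq s\leq R$ and the direction of $\beta$ is within $w_R/2$ of $\xi$.}
\end{equation}

\subsection{The number of branches}

\begin{Lemma}\label{lem_sparse}
For fixed $\varepsilon\in(0,1/2)$, the quantity $\E(N_s^{2s,\xi}-\lfloor s^\varepsilon\rfloor)_+$ is negligible.
\end{Lemma}

\begin{proof}
Put $n\coloneqq\lfloor s^\varepsilon\rfloor$ and $\ell\coloneqq\lfloor s^{1-\varepsilon/4}\rfloor$. Partition the cap of radius $w_s$ around $\xi$ into at most $n$ cells of diameter at most $s^{-1/2-\varepsilon/4}$. Let $s+\ell\leq u\leq2s$. If $N_u>n$, mark $n$ particles of $S_u$, including one in each occupied cell. By Proposition~\ref{prop_coal}, each unmarked particle has merged with a marked one by level $u-\ell$ with conditional probability at least $c\varepsilon$. Hence $\E(N_{u-\ell}-n)_+\leq(1-c\varepsilon)\E(N_u-n)_+$. Iterate $\lfloor s^{\varepsilon/4}\rfloor$ times, starting from \eqref{eq_Gamma}.
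\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_count} for $d\leq3$]
Let $\Xi'_s$ be a $w_{2s}/2$-net of $\Sp$ with at most $Cs^{(d-1)/2}$ points. By Lemma~\ref{lem_sparse}, \eqref{eq_contain} and the Borel--Cantelli lemma, almost surely $X_s(\beta)$ takes at most $Cs^{(d-1)/2+\varepsilon}$ values for all large $s$. Since $X_{\lceil r\rceil}(\beta)$ determines the edge of $\beta$ counted by $\chi_r$, the upper bound follows.

Conversely, every direction is attained. By Theorem~\ref{thm_straight}, $\Sp$ is therefore covered by $\chi_r$ caps of radius $C\sqrt{\log r/r}$ when $r$ is large. Thus $\chi_r\geq c(r/\log r)^{(d-1)/2}$.
\end{proof}

\subsection{Uniqueness in dimension $3$}

We adapt the pairing argument of Bramson and Griffeath \cite{BG} for coalescing random walks.

\begin{proof}[Proof of Theorem \ref{thm_main}\textnormal{(ii)}]
Let $s_j\coloneqq\lceil\exp((10/9)^j)\rceil$, and consider the particles with direction $\xi$ and $R=2s_J$. Let $j_0\leq j<J$, where $j_0$ is a large constant. Write $s\coloneqq s_{j+1}$, $a\coloneqq\E N_s$ and $b\coloneqq\E N_{s_j}$. Lemma~\ref{lem_sparse} gives $b\leq a\leq2s^{1/4}$.

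\textbf{Step 1: if $b\geq1$, then $b\leq Ca^{2/3}$.} We use a small constant $c_1$ and large constants $C_1,C_2$, chosen in this order. Put $A^2\coloneqq C_1a/b$ and $h\coloneqq C_2a/b^2\geq s^{-1/4}$. If $h>1/2$ the claim is immediate, so assume $h\leq1/2$.

Let $t\in[2s_j,s/\log^2s]$. Each particle of $S_t$ comes from a particle of $S_s$, and $w_s\leq t^{-1/2}$. Proposition~\ref{prop_fluct}(b) thus gives
\[\E\sum_{y\in S_t}\|\hat y-\xi\|^2\leq Ca/t.\]
As $\E N_t\geq b$, the cap of radius $A/\sqrt t$ around $\xi$ contains on average at least $b/2$ particles. Partition it into at most $CA^2/(c_1^2h)\leq b/4$ cells of diameter at most $c_1\sqrt{h/t}$. Pair the particles within each cell, leaving at most one per cell alone. This produces on average at least $b/8$ disjoint pairs.

Put $\ell\coloneqq\lfloor ht\rfloor\in[t^{1/4},t/2]$. Each pair has $\Delta_t+M_t\leq2c_1\sqrt{ht}$. By Proposition~\ref{prop_coal}, it has merged by level $t-\ell$ with conditional probability at least $c/\log s$. Therefore
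\[\E N_t-\E N_{t-\ell}\geq cb/\log s.\]
Since $s_j\sim s^{9/10}$, at least $c(\log s)/h$ consecutive descents of this kind fit in the range of $t$. Summing gives $a\geq cb/h=cb^3/(C_2a)$, which is the claim.

\textbf{Step 2: conclusion.} By Step 1, $x_j\coloneqq\log(1+\E N_{s_j})$ satisfies $x_j\leq C+\frac23x_{j+1}$. Also $x_J\leq C(10/9)^J$. As $\frac23\cdot\frac{10}9<1$,
\[\limsup_{J\to\infty}\E N_{s_j}\leq C\quad\text{for every }j\geq j_0.\]
Next, apply Proposition~\ref{prop_coal} from level $s=s_{j+1}$ with $t=\ell=s_j$. Here $s\sqrt\ell/t\sim s^{11/20}$ and $\Delta_s\leq2\sqrt s\log s$, so any two particles merge with probability at least $c$. Marking one particle gives
\[\E(N_{s_j}-1)_+\leq(1-c)\,\E(N_{s_{j+1}}-1)_+.\]
Hence $\limsup_J\P(N_{s_j}\geq2)\leq C(1-c)^i$ for every $i$, and this limit is $0$.

If two branches have direction $\xi$, then by \eqref{eq_contain} there is $j\geq j_0$ such that $N_{s_j}^{2s_J,\xi}\geq2$ for all $J>j$. This has probability zero. Existence follows from Proposition~\ref{prop_HN}.
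\end{proof}

\subsection{No three branches in dimension $2$}

In the plane, a failed attempt to merge is quickly followed by another one.

\begin{Lemma}\label{lem_amp}
Let $d=2$, let $s$ be large, and consider two paths with $\Delta_s\leq s^{1/100}$. The $\P_s$-probability that they are tame and have not merged at every level in $[s/2,s]$ is at most $s^{-1/20}$.
\end{Lemma}

\begin{proof}
We proceed in rounds. A round starts at a level $u\geq s-s^{2/3}$ with $\Delta_u\leq s^{1/100}$. If one of the paths is not tame there, the event does not occur and we stop. Otherwise, apply Lemma~\ref{lem_enc} with $\ell=u-t=\lfloor\sqrt s\rfloor$. Except with probability $s^{-1/10}$, the paths become $M_u/2$-close at some level $u'\in[u-\ell,u]$, and we take the highest one.

The round ends at $u''\coloneqq u'-\lceil3T(M_s)\rceil$. By Lemma~\ref{lem_glue}, the paths have merged by then with conditional probability at least $p_0$. By Lemma~\ref{lem_reg}, except with negligible conditional probability, $\Delta_{u''}\leq M_s^3+CM_sT(M_s)\leq s^{1/100}$, so a new round can start. There is room for $n\coloneqq\lceil\log^2s\rceil$ rounds. The probability is thus at most $(1-p_0)^n+2ns^{-1/10}\leq s^{-1/20}$.
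\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}\textnormal{(i)}]
Say that a triple of points of $\Gamma_s$ \emph{survives to level $t$} if, at every level $u\in[t,s]$, their vertices $X_u$ are distinct, are tame, and have directions within $w_u$ of each other. Let $t_j\coloneqq\lceil\exp((30/29)^j)\rceil$, and take $s=t_{j+1}$ and $t=t_j$ with $j$ large.

Consider a triple that satisfies these conditions at level $s$. Apply Lemma~\ref{lem_enc} with $M=M_s$, lower level $2t$ and $\ell=2t$. Then $\Delta\leq2\sqrt s\log s$ and $\Sigma=s/\sqrt{2t}$. Except with probability $C(t/s)\log^2s$, two of the paths are $M_s/2$-close at some level $u\geq2t$. Lemma~\ref{lem_amp}, applied at the highest such level, bounds the conditional probability of survival to level $t$ by $t^{-1/20}\leq t/s$. So the triple survives with $\P_s$-probability at most $(t/s)^{3/4}$. By successive conditioning, a triple of $\Gamma_{t_J}$ survives to level $t_j$ with conditional probability at most $(t_j/t_J)^{3/4}$.

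Now let $s=t_J$, and consider the triples contained in one of the sets $S_s^{2s,\xi}$ with $\xi\in\Xi'_s$. This family is $\A_s$-measurable. By Lemma~\ref{lem_sparse} with $\varepsilon=1/20$, it has at most $Cs^{1/2+3/20}$ members, except with negligible probability. The probability that one of them survives to level $t_j$ is therefore at most $Ct_j^{3/4}t_J^{-1/10}+o(1)$, which tends to $0$ as $J\to\infty$.

Suppose that three branches share a direction. By \eqref{eq_star} and \eqref{eq_contain}, for all large $j$ and all $J>j$, their vertices $X_{t_J}$ form such a triple and survive to level $t_j$. This event has probability zero.
\end{proof}

\end{document}
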